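# How far can an efficient algorithm beat Turán's bound?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Turán's theorem gives a $(d+1)$-approximation for the maximum independent set in graphs of degree $d$. We give a randomized polynomial-time algorithm with ratio $\tilde O(d/\log^2 d)$, which matches the known NP-hardness up to $\log\log d$ factors. Previously, polynomial time gave $\tilde O(d/\log d)$, and the ratio $\tilde O(d/\log^2 d)$ needed time exponential in $d$. For graphs of *average* degree $d$, we show that the threshold is instead $\tilde\Theta(d/\log^{3/2}d)$. Finally, we show that deciding whether Turán's bound can be exceeded by one takes time $2^{\Theta(d\log d)}n^{O(1)}$ under the Exponential Time Hypothesis. This settles the questions left open by Fomin, Golovach, Sagunov and Simonov.

## 1. Introduction

A graph with $n$ vertices and average degree $d$ has an independent set of size at least $n/(d+1)$, and the minimum-degree greedy algorithm finds one. Fomin, Golovach, Sagunov and Simonov [FGSS] asked how far efficient algorithms can go beyond this bound. They studied additive improvements. The multiplicative version of the question is the approximability of Independent Set in terms of the degree. We treat both.

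Logarithms are natural, and $\tilde O,\tilde\Theta$ hide powers of $\log\log d$.

### Approximation

For maximum degree $d$, the previous results were as follows.

| Ratio | Time | Source |
|---|---|---|
| $O(d/\log\log d)$ | polynomial | Halldórsson and Radhakrishnan [HR] |
| $O(d\log\log d/\log d)$ | polynomial | Alon and Kahale [AK], Halldórsson [Hd], Halperin [Hp] |
| $O(d/\log d)$ | $n^{O(1)}\exp(\log^{O(1)}d)$ | Bansal [B] |
| $O(d(\log\log d)^2/\log^2d)$ | $n^{O(1)}2^{O(d)}$ | Bansal, Gupta and Guruganesh [BGG] |

When $d$ is close to $n$, algorithms for general graphs do better; see [F, L]. On the hardness side, Austrin, Khot and Safra [AKS] proved the following bound under the Unique Games Conjecture, and Bhangale and Khot removed that assumption.

**Theorem A** [BK]. *There is $c_0>0$ such that, for every sufficiently large constant $\Delta$, no randomized polynomial-time algorithm approximates the maximum independent set in graphs of maximum degree $\Delta$ within $c_0\Delta/\log^2\Delta$, unless $\mathrm{NP}\subseteq\mathrm{BPP}$.*

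For $16\le d\le n$, put
$$\Lambda=\log\log d\cdot\Big(1+\frac{\log d\,\log\log d}{\log n}\Big).$$
Thus $\Lambda=O(\log\log d)$ when $d\le n^{1/\log\log n}$, and $\Lambda=O((\log\log d)^2)$ always. The algorithms in the next two theorems succeed with high probability. Their running times are bounded by a fixed polynomial in the input size, independent of $d$.

**Theorem 1.** *A randomized polynomial-time algorithm approximates the maximum-weight independent set in graphs of maximum degree $d$ within*
$$O\big(d\Lambda/\log^2 d\big).$$
*The same ratio is achievable for unweighted $d$-degenerate graphs.*

For $d\le n^{1/\log\log n}$, this improves the polynomial-time ratio by a factor $\log d$, and it also improves the ratio of the $2^{O(d)}$-time algorithm. For constant $d$, it is within $O(\log\log d)$ of Theorem A. We do not close this last gap.

Average degree, the parameter in Turán's theorem, has a different threshold.

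**Theorem 2.** *In unweighted graphs of average degree at most $d$, a randomized polynomial-time algorithm achieves the ratio $O(d\sqrt\Lambda/\log^{3/2}d)$. Conversely, there is $c>0$ such that, for every sufficiently large constant $d$, no such algorithm achieves the ratio*
$$\frac{c\,d}{\log^{3/2}d\,\sqrt{\log\log d}}$$
*unless $\mathrm{NP}\subseteq\mathrm{BPP}$.*

In particular, the ratio $\tilde O(d/\log^2d)$ does not carry over to average degree, contrary to a passing remark in [BGG]. Deleting the vertices of high degree can destroy the optimum.

### Exact algorithms

Let $t_r(n)$ be the number of edges of the $r$-partite Turán graph, and let $\xi=\lfloor n/r\rfloor$. The algorithms of [FGSS] decide two questions:

- whether $\alpha(G)\ge n/(d+1)+t$, in time $2^{O(td^2)}n^{O(1)}$;
- whether a graph with at least $t_r(n)-k$ edges contains $K_{r+\tau}$, in time $2^{O(\tau\xi^2+k)}n^{O(1)}$.

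The authors asked whether the right dependence on $\xi$ is single-exponential or subexponential. They also asked whether there are compressions of size linear in $\xi$, or in $d$. Under the Exponential Time Hypothesis (ETH), the dependence is neither, and there are no such compressions.

**Theorem 3.** *Let $t,\tau\ge1$.*

*(a) For a graph of average degree $d$, one can decide whether $\alpha(G)\ge n/(d+1)+t$ in time $(d+2)^{O(t(d+1))}n^{O(1)}$.*

*(b) For a graph with at least $t_r(n)-k$ edges, one can decide whether it contains $K_{r+\tau}$ in time $(\xi+1)^{O((\tau-1)\xi+k/\xi)}n^{O(1)}$.*

*(c) Assume ETH. Problem (a) with $t=1$ has no $2^{o(d\log d)}n^{O(1)}$-time algorithm, and no polynomial-time compression to Independent Set on $O(d)$ vertices. Problem (b) with $\tau=2$ and $k=0$ has no $2^{o(\xi\log\xi)}n^{O(1)}$-time algorithm, and no polynomial-time compression to Clique on $O(\xi)$ vertices.*

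### Method and credits

The algorithm of [BGG] colours every neighbourhood and applies a theorem of Johansson. Finding these colourings is what costs $2^{O(d)}$.

We instead run a local search on an entropy-minus-energy potential. This potential was used by Davies [D] and in OpenAI's proof of the Ajtai–Erdős–Komlós–Szemerédi conjecture [O]. From [O] we take the perturbation identity (1) below, and the scheme of charging each chosen vertex for the resulting drop in potential. That proof is existential and works with a global maximizer.

Our main observation is that an expensive neighbourhood need not be coloured. A single subset of slightly smaller density is enough to raise the potential. We find such a subset by guessing a short fingerprint, as in the container method of Kleitman and Winston [KW]. If the guessing fails, we have found a region that contributes little to any independent set. We discard it, following the subgraph-removal method of [BH, F] in the local-ratio form of [BE]. The starting point of the search comes from a smooth version of the Gaussian rounding in [KMS, Hp].

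**Conventions for Sections 2–5.** We assume that $d\le n$ is an integer exceeding a large absolute constant, since otherwise the greedy algorithm suffices. We put $\ell=\log d$. For a vector $\mu$, write $\mu(S)=\sum_{u\in S}\mu_u$.

The vertex weights are $p_u$, and $\alpha_p$ is the maximum weight of an independent set. We assume $p_u\in\{1,\dots,2n\}$. To arrange this, replace $p_u$ by $\lfloor 2np_u/\max p\rfloor$ and delete the vertices of weight zero, which costs a factor of at most two. Unweighted graphs have $p\equiv1$. The letter $c$ denotes positive absolute constants.

## 2. Finding a sparse set

Fix an integer $\kappa\ge2$. A nonzero vector $\mu\ge0$ on the vertices is an **obstruction** if $\mu(I)<\mu(V)/\kappa$ for every independent set $I$.

**Lemma 4.** *Let $0<\varepsilon\le1/3$, and let $\mu\ge0$ be a nonzero vector on a graph with vertex set $S$. There is a polynomial-time randomized procedure with the following property. If $\mu$ is not an obstruction, then with probability at least $(8\kappa)^{-(\log\kappa)/\varepsilon}$ it returns a set $U\subseteq S$ with*
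$$\mu(U)\ge\frac{\mu(S)}{2\kappa^2},\qquad \mu(N(u)\cap U)\le2\varepsilon\mu(U)\quad\text{for all }u\in U.$$

*Proof.* Start with $T=S$. Let
$$X=\{u\in T:\mu(N(u)\cap T)>\varepsilon\mu(T)\}.$$
If $\mu(X)\le\mu(T)/2$, return $U=T\setminus X$. Otherwise make one of the following moves, each with probability $1/2$, and repeat.

- (A) Replace $T$ by $T\setminus X$.
- (B) Choose $u\in X$ with probability proportional to $\mu_u$, and replace $T$ by $T\setminus N(u)$.

Every move shrinks $T$, so the procedure takes polynomial time.

Fix an independent set $I$ with $\mu(I)\ge\mu(S)/\kappa$, and let $\rho=\mu(I\cap T)/\mu(T)$. If $\mu(I\cap X)<\mu(I\cap T)/4$, the *correct* move is (A). Otherwise a move is correct if it is (B) with $u\in I$.

A correct move (A) keeps at least $3/4$ of $\mu(I\cap T)$ and at most half of $\mu(T)$. It therefore multiplies $\rho$ by at least $3/2\ge e^\varepsilon$. A correct move (B) preserves $I\cap T$ and multiplies $\rho$ by at least $1/(1-\varepsilon)\ge e^\varepsilon$.

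While all moves have been correct, we thus have $\rho\ge1/\kappa$, and the next move is correct with probability at least $\rho/8\ge1/(8\kappa)$. Since $\rho\le1$, such a run has at most $(\log\kappa)/\varepsilon$ moves, of which at most $\log_{3/2}\kappa$ have type (A). So with the stated probability all moves are correct, and then the final set $T$ satisfies
$$\mu(T)\ge(3/4)^{\log_{3/2}\kappa}\,\mu(I)\ge\mu(S)/\kappa^2.$$
Both conclusions follow from $\mu(U)\ge\mu(T)/2$ and the definition of $X$. ∎

## 3. The local search

Let $h(x)=x(1-\log x)$, with $h(0)=0$. This function increases on $[0,1]$ and has maximum $h(1)=1$. For a real vector $z$ and a nonnegative vector $w$, define
$$Q(z)=\sum_{uv\in E}(p_u+p_v)z_uz_v,\qquad \Phi(w)=\sum_up_uh(w_u)-Q(w).$$
Then $\Phi\le p(V)$, and replacing each $w_u$ by $\min(w_u,1)$ does not decrease $\Phi$.

For $w_u>0$, the partial derivative of $\Phi$ is
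$$g_u=p_u\log(1/w_u)-\sum_{v\in N(u)}(p_u+p_v)w_v.$$
Set $w_ug_u=0$ when $w_u=0$. Let $\psi(x)=x\log x-x+1$. It satisfies $\psi(0)=1$ and $\psi(x)\le(x-1)^2$, and also $\psi(x)\le x\log x$ for $x\ge1$. For any vector $f\ge0$, with products of vectors taken coordinatewise, direct expansion gives
$$\Phi(fw)-\Phi(w)=\sum_uw_ug_u(f_u-1)-\sum_up_uw_u\psi(f_u)-Q\big((f-1)w\big).\tag{1}$$

**Proposition 5.** *Let $D$ be an integer with $64\log\kappa\le D\le\ell$. There is a randomized algorithm that takes a weighted graph on at most $n$ vertices and a vector $w^0\in[0,1]^V$ of polynomial bit length. It runs in time $n^{O(1)}d^{O((\log\kappa)^2/D)}$ and, with high probability, returns either an obstruction or an independent set $I$ with*
$$p(I)\ge\frac{\Phi(w^0)}{3D\ell}-\frac{p(V)}{d^2}.$$

*Proof.* Put
$$L=\lceil2\ell\rceil+2,\qquad \varepsilon=\frac{D}{288L},\qquad \eta=\frac1{8n\kappa^2d^2}.$$
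Start with $w=w^0$ and $I=\emptyset$. After every update, truncate the coordinates of $w$ at $1$. All updates are multiplicative, so a zero coordinate stays zero. Repeat the following steps.

**Step 1: make $w$ nearly stationary.** Suppose $|w_ug_u|>\eta/2$. Multiply $w_u$ by $1+\theta$ or $1-\theta$ according to the sign of $g_u$, where $\theta=\eta/(8n)$. By (1), this raises $\Phi$ by at least
$$\theta\eta/2-2n\theta^2=\eta^2/(32n).$$
We evaluate each $w_ug_u$ to within $\eta/4$, and make such an update whenever an estimate exceeds $3\eta/4$ in absolute value. When no update applies, $|w_ug_u|\le\eta$ for all $u$. Consequently,
$$\Big|\sum_uw_ug_u(f_u-1)\Big|\le d^{-2}\qquad\text{whenever }0\le f\le8\kappa^2.\tag{2}$$

**Step 2: choose a vertex.** If all $w_u<d^{-2}$, stop and return $I$. Otherwise choose $v$ with $w_v\ge d^{-2}$. Let $w_X$ denote the vector that equals $w$ on $X$ and zero elsewhere, and put
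$$S=N[v],\qquad \nu=\sum_{u\in S}p_uw_u,\qquad M=Q(w_S).$$
Since $g_v\ge-\eta d^2\ge-p_v$, we have $\sum_{u\in N(v)}(p_u+p_v)w_u\le p_v(2\ell+1)$. Hence
$$w(S)\le L,\qquad d^{-2}\le\nu\le Lp_v.\tag{3}$$

**Step 3: if $M\le D\nu$, take the vertex.** Add $v$ to $I$, set $w$ to zero on $S$, and return to Step 1. By (1)–(3), the potential falls by at most
$$d^{-2}+\nu+M\le(D+2)Lp_v.\tag{4}$$
No vertex of $N[v]$ is chosen later, so $I$ stays independent.

**Step 4: if $M>D\nu$, raise the potential.** For $u\in S$, let
$$b_u=\sum_{u'\in N(u)\cap S}(p_u+p_{u'})w_{u'},$$
so that $\sum_{u\in S}w_ub_u=2M$. Let $S'$ consist of the vertices $u\in S$ satisfying both $b_u\ge Dp_u/2$ and $b_u\ge M/(2L)$. The other vertices contribute at most $D\nu/2+Mw(S)/(2L)\le M$ to this sum.

Define $\mu_u=w_ub_u$ on $S'$, and $\mu_u=0$ elsewhere. Then $M\le\mu(S')\le2M$, and
$$p_uw_u\le\frac{2\mu_u}{D},\qquad w_u\le\frac{2L\mu_u}{M}\qquad(u\in S').\tag{5}$$

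Run the procedure of Lemma 4 on $(G[S'],\mu)$ independently $\lceil n(8\kappa)^{(\log\kappa)/\varepsilon}\rceil$ times, and check each output against the two inequalities of that lemma. If none passes, stop and return $\mu$. The probability of this happening when $\mu$ is not an obstruction is at most $e^{-n}$.

Otherwise let $U$ be an output that passes, and put $\lambda=\lceil4M/\mu(U)\rceil$. Since $M/(2\kappa^2)\le\mu(U)\le2M$,
$$4M\le\lambda\mu(U)\le6M,\qquad 2\le\lambda\le8\kappa^2.$$
Let $f$ equal $\lambda$ on $U$, zero on $S\setminus U$, and one outside $S$. We claim that $\Phi(fw)\ge\Phi(w)+d^{-2}$.

By (5) and the sparsity of $U$,
$$\lambda^2Q(w_U)=\lambda^2\sum_{u\in U}p_uw_u\,w(N(u)\cap U)\le\lambda^2\cdot\frac{2\mu(U)}{D}\cdot\frac{4\varepsilon L\mu(U)}{M}\le\frac{288\varepsilon L}{D}M=M.$$
Therefore
$$Q((f-1)w)=Q(\lambda w_U-w_S)=\lambda^2Q(w_U)-\lambda\mu(U)+M\le-2M.$$
Using (5) again, together with $D\ge64\log\kappa$,
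$$\sum_up_uw_u\psi(f_u)\le\nu+\frac{2\mu(U)}{D}\lambda\log\lambda\le\frac{1+12\log(8\kappa^2)}{D}M\le M.$$
By (1) and (2), the potential rises by at least $M-d^{-2}$. This is at least $d^{-2}$, because $M>D\nu\ge2d^{-2}$. The claim follows. Replace $w$ by $fw$ and return to Step 1.

**Running time.** We have $-n^{O(1)}\le\Phi\le p(V)$ throughout. Only Step 3 lowers $\Phi$, and its total effect is at most $(D+2)Lp(V)$. Every other update raises $\Phi$ by $n^{-O(1)}$, so there are polynomially many updates. The multipliers have $O(\log n)$ bits, so all numbers keep polynomial length. Each execution of Step 4 uses $n\,d^{O((\log\kappa)^2/D)}$ trials. The total error probability is at most $n^{O(1)}e^{-n}$.

**Weight of $I$.** If the algorithm stops in Step 2, then $\Phi(w)\le p(V)h(d^{-2})\le Lp(V)/d^2$. By (4),
$$\Phi(w^0)\le(D+2)L\,p(I)+Lp(V)/d^2.$$
Since $(D+2)L\le3D\ell$, the stated bound follows. ∎

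The next lemma disposes of obstructions. We regard a vector on $W\subseteq V$ as zero outside $W$.

**Lemma 6.** *Suppose a randomized polynomial-time rule assigns a starting vector $w^W\in[0,1]^W$ to each $W\subseteq V$. Within the time bound of Proposition 5, one can find a set $W$ and an independent set $I\subseteq W$ such that, with high probability,*
$$\alpha_p(G)\le\alpha_p(G[W])+\frac{p(V)}\kappa,\qquad p(I)\ge\frac{\Phi(w^W)}{3D\ell}-\frac{p(W)}{d^2}.\tag{6}$$

*Proof.* Start with $W=V$ and a budget vector $q=p$. Apply Proposition 5 to $G[W]$, with the original weights $p$ and the starting vector $w^W$. If it returns an independent set, stop.

If it returns $\mu$, subtract $\gamma\mu$ from $q$, where $\gamma$ is as large as possible subject to $q\ge0$. Delete from $W$ the vertices whose budget is now zero, and restart. There are at most $n$ restarts. If we scale $\mu$ to be integral, each restart multiplies the common denominator of $q$ by one entry of $\mu$, so bit lengths stay polynomial.

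With high probability, all the returned vectors $\mu_i$ are obstructions. The vector $\sum_i\gamma_i\mu_i$ is at most $p$ everywhere, and it equals $p$ outside the final set $W$. So every independent set $J$ satisfies
$$p(J\setminus W)\le\sum_i\gamma_i\mu_i(J)\le\frac1\kappa\sum_i\gamma_i\mu_i(V)\le\frac{p(V)}\kappa.$$
This proves the first inequality in (6). The second is the guarantee of Proposition 5. ∎

## 4. The starting vector

**Lemma 7.** *Given $W\subseteq V$, one can find in randomized polynomial time a vector $w\in[0,1]^W$ for which the following holds with high probability.*

*(i) If $G$ has maximum degree at most $d$, or is unweighted and $d$-degenerate, then $\Phi(w)\ge c\,\ell^3\alpha_p(G[W])/d$.*

*(ii) If $G$ is unweighted and has average degree at most $d$, then $\Phi(w)\ge c\,\ell^4\alpha(G[W])^2/(dn)$.*

*Proof.* Assume $W\neq\emptyset$. The standard semidefinite relaxation has a unit vector $\mathbf v_0$ and vectors $\mathbf v_u$ for $u\in W$, subject to
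$$x_u:=\langle\mathbf v_u,\mathbf v_0\rangle=|\mathbf v_u|^2,\qquad \langle\mathbf v_u,\mathbf v_v\rangle=0\quad(uv\in E).$$
These constraints force $0\le x_u\le1$. The maximum of $\sigma=\sum_up_ux_u$ is at least $\alpha_p(G[W])$. In polynomial time we find a feasible solution with $\sigma\ge\alpha_p(G[W])/2$ [GLS].

Put $\mathbf y_u=(\mathbf v_u-x_u\mathbf v_0)/\sqrt{x_u}$, with $\mathbf y_u=0$ if $x_u=0$. Then $|\mathbf y_u|\le1$, and $\langle\mathbf y_u,\mathbf y_v\rangle=-\sqrt{x_ux_v}$ on every edge.

For integers $0\le a\le\ell$, let $W_a=\{u\in W:x_u\ge a/\ell\}$. We have $\sum_ap(W_a)\ge\ell\sigma$ and $\sum_{a\ge0}e^{-a/8}<9$. So we can fix $a$ such that $P=p(W_a)$ satisfies
$$e^{a/8}P\ge\ell\sigma/9.\tag{7}$$
Put $R=2P$ in case (i), and $R=n$ in case (ii). In both cases $R\ge P$ and $Q(\mathbf 1_{W_a})\le dR$.

Let $\mathbf z$ be a standard Gaussian vector, and put
$$F_u=\exp\Big(\tfrac{\sqrt\ell}{2}\langle\mathbf z,\mathbf y_u\rangle-\tfrac\ell8|\mathbf y_u|^2\Big).$$
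The Gaussian moment generating function gives $\mathbb EF_u=1$ and $\mathbb E[F_u\log F_u]=\ell|\mathbf y_u|^2/8\le\ell/8$. On every edge inside $W_a$, it also gives
$$\mathbb E[F_uF_v]=\exp\big(\tfrac\ell4\langle\mathbf y_u,\mathbf y_v\rangle\big)\le e^{-a/4}.$$
Set $w_u=\beta F_u$ on $W_a$ and $w_u=0$ elsewhere, where
$$\beta=\frac{\ell e^{a/4}P}{8dR}\le\frac{\ell d^{1/4}}{8d}\le d^{-1/2}.$$
Then $\mathbb Eh(\beta F_u)\ge\beta(\ell/2-\ell/8)$. Hence
$$\mathbb E\Phi(w)\ge\tfrac38\beta\ell P-\beta^2e^{-a/4}dR=\tfrac14\beta\ell P=\frac{\ell^2e^{a/4}P^2}{32dR}=:\Phi_0.$$
By (7), $\Phi_0$ is at least a constant times the required bound in both cases.

Finally, $\Phi\le p(V)\le2n^2$ and $\Phi_0\ge n^{-O(1)}$. A sample therefore has $\Phi(w)\ge\Phi_0/2$ with probability at least $\Phi_0/(2p(V))\ge n^{-O(1)}$. Take the best of polynomially many samples and truncate it at $1$. On $[0,1]^W$, a sufficiently small inverse-polynomial error in the coordinates changes $\Phi$ by less than $\Phi_0/4$, so finite precision suffices. ∎

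## 5. Proofs of Theorems 1 and 2

**The algorithms.** Take
$$\kappa=\lceil\ell^3\rceil,\qquad D=\Big\lceil64\log\kappa+\frac{\ell(\log\kappa)^2}{\log n}\Big\rceil.$$
Then $D=\Theta(\Lambda)$, $D\le\ell$ for large $d$, and $d^{O((\log\kappa)^2/D)}=n^{O(1)}$. Apply Lemma 6 with the starting vectors of Lemma 7, obtaining $W$ and $I$.

Also compute an independent set of weight at least $p(V)/(d+1)$. For Theorem 1, take the heaviest class of a greedy $(d+1)$-colouring. For Theorem 2, use the minimum-degree greedy algorithm. Return the better of this set and $I$, and call its weight $A$.

Since $p(V)\le(d+1)A$, the inequalities (6) give
$$\alpha_p(G)\le\alpha_p(G[W])+O(d/\ell^3)\,A,\qquad \Phi(w^W)\le6D\ell A.$$
In case (i) of Lemma 7, this yields $\alpha_p(G[W])=O(dD/\ell^2)\,A$, which proves Theorem 1. In case (ii), it yields
$$\alpha(G[W])^2=O(dnD/\ell^3)\,A=O(d^2D/\ell^3)\,A^2,$$
which proves the upper bound in Theorem 2.

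**The lower bound in Theorem 2.** Let $d$ be a large constant, and suppose $\mathcal A$ is a $\rho$-approximation for graphs of average degree at most $d$. Put
$$\Delta=\Big\lfloor c_1d\sqrt{\log d/\log\log d}\Big\rfloor,\qquad s=\lfloor d/2\rfloor,$$
where $c_1>0$ is a small absolute constant. We build an approximation algorithm for graphs $G$ of maximum degree $\Delta$.

Apply Lemma 6 with $\Delta$ in place of $d$, using $\ell=\log\Delta$, $\kappa=\lceil\ell^3\rceil$ and $D=\lceil64\log\kappa\rceil$. Use the constant starting vector $\beta=\ell/(8\Delta)$. Its potential is at least $|W|(\beta\ell/2-\Delta\beta^2)\ge\ell^2|W|/(32\Delta)$. For large $\Delta$, (6) then gives
$$|I|\ge\frac{\ell|W|}{192\Delta D}.$$

If $W\ne\emptyset$, let $G'$ be the disjoint union of $G[W]$ and $|I|$ copies of $K_s$. Its average degree is at most
$$s+\frac{\Delta|W|}{s|I|}\le s+\frac{192\Delta^2D}{s\ell}\le d,$$
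provided $c_1$ is small enough. The set that $\mathcal A$ finds in $G'$ has at least $\alpha(G[W])/\rho-|I|$ vertices in $W$. So either its intersection with $W$, or $I$ itself, has size at least $\alpha(G[W])/(2\rho)$.

Take the best of these two sets and a greedy independent set of $G$. By (6), this approximates $\alpha(G)$ within $2\rho+(\Delta+1)/\ell^3$. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, Theorem A forces
$$\rho=\Omega\Big(\frac{\Delta}{\log^2\Delta}\Big)=\Omega\Big(\frac{d}{\log^{3/2}d\,\sqrt{\log\log d}}\Big).$$
This completes the proof of Theorem 2. ∎

## 6. Exact algorithms above Turán's bound

This section is independent of Sections 2–5. Like [FGSS] and Füredi [Fü], we start from Erdős's greedy partition.

**Lemma 8.** *Let $G$ have $n$ vertices and $m$ edges, let $\xi\ge1$ and $s$ be integers, and put*
$$B=\xi(\xi+1)s-2\xi n+2m.$$
*If $B<0$, then $\alpha(G)>s$. Otherwise one can decide whether $\alpha(G)>s$ in time $(\xi+1)^{O(B/\xi)}n^{O(1)}$.*

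*Proof.* Repeatedly choose a vertex of minimum degree in the remaining graph and remove its closed neighbourhood. This gives a partition $V_1,\dots,V_q$, and the $q$ chosen vertices are independent.

Let $a_i=|V_i|$. Let $e_i$ count the edges inside $V_i$, and let $c_i$ count the edges from $V_i$ to later parts. Call edges between different parts *cross edges*, and let $C=\sum_ic_i$ be their number. The minimum-degree choice gives
$$2e_i+c_i\ge a_i(a_i-1).\tag{8}$$
Since $a_i$ and $\xi$ are integers,
$$\delta_i:=(a_i-\xi)(a_i-\xi-1)=a_i(a_i-1)-2\xi a_i+\xi(\xi+1)\ge0.$$
For a graph $H$, put $\varphi(H)=2\xi|V(H)|-2|E(H)|$. Summing (8) gives
$$0\le C+\sum_i\delta_i\le\xi(\xi+1)q-\varphi(G).$$
This argument applies to every graph $H$, so
$$\xi(\xi+1)\alpha(H)\ge\varphi(H).\tag{9}$$
As $B=\xi(\xi+1)s-\varphi(G)$, the first assertion follows. If $q>s$, answer yes. We may therefore assume
$$C+\sum_i\delta_i\le B.\tag{10}$$

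*Many non-edges inside the parts force a yes answer.* Call a vertex *light* if it is incident with at most $\xi/8$ cross edges. By (10), at most $16B/\xi$ vertices are not light.

Greedily choose a maximal family of $j$ pairs of light vertices such that each pair lies within one part, different pairs lie in different parts, and the union $J$ of the pairs is independent. Let $Z$ be the union of these $j$ parts and $N(J)$.

Deleting $Z$ removes at most $\sum a_i+j\xi/4$ vertices. By (8), it removes at least $\sum a_i(a_i-1)/2$ edges. Here both sums run over the $j$ chosen parts. Since $\delta_i\ge0$,
$$\varphi(G-Z)\ge\varphi(G)-j\xi(\xi+1)-j\xi^2/2.$$
Also $\alpha(G)\ge2j+\alpha(G-Z)$. Applying (9) to $G-Z$, we get
$$\xi(\xi+1)\alpha(G)\ge\xi(\xi+1)s-B+\tfrac12j\xi(\xi+1).$$
So we answer yes if $j\xi(\xi+1)>2B$.

*Otherwise few choices remain.* Let $Y$ be the union of $Z$, the vertices that are not light, and all parts with $a_i>2\xi$. Such a part has $\delta_i\ge a_i\xi/2$, so these parts contain at most $2B/\xi$ vertices in total. Hence
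$$|Y|\le16B/\xi+2B/\xi+j(2\xi+\xi/4)\le23B/\xi.$$
By the maximality of the family of pairs, every set $V_i\setminus Y$ is a clique. Each of these cliques has at most $2\xi$ vertices.

Suppose a part is disjoint from $Y$ and contains a vertex incident with no cross edge. Then the part is a clique and is the closed neighbourhood of that vertex. Deleting it lowers the independence number by exactly one. Delete all such parts.

At most $|Y|$ of the remaining parts meet $Y$. In each of the others, every vertex is incident with a cross edge, so their total size is at most $2C$. We always have $a_i+\delta_i\ge\xi$, so by (10) there are at most $2B/\xi$ such parts.

Now try every subset of $Y$ together with at most one vertex from each remaining clique $V_i\setminus Y$. There are at most $2^{23B/\xi}(2\xi+1)^{25B/\xi}$ choices, and they determine $\alpha(G)$. ∎

**Proof of Theorem 3(a).** Take $\xi=\lfloor d+1\rfloor$ and $s=\lceil n/(d+1)+t\rceil-1$. Since $(d+1-\xi)(d-\xi)\le0$,
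$$\varphi(G)=n(2\xi-d)\ge\xi(\xi+1)\frac n{d+1}.$$
Thus $B\le t\xi(\xi+1)$, and Lemma 8 applies. ∎

**Proof of Theorem 3(b).** Apply Lemma 8 to the complement graph, with $s=r+\tau-1$. The parts of the Turán graph have size $\xi$ or $\xi+1$. So the number $m$ of edges in the complement satisfies
$$2m\le2\xi n-r\xi(\xi+1)+2k.$$
Thus $B\le(\tau-1)\xi(\xi+1)+2k$. ∎

**Proof of Theorem 3(c).** Under ETH, 3-colourability of $N$-vertex graphs of maximum degree four cannot be decided in time $2^{o(N)}$. This fact, and the idea of grouping vertices, appear in [CFG+].

Let $H$ be such a graph, with $N$ large. Split its vertices into $g=\Theta(N/\log N)$ groups of size at most $\log_{81}N$. Each group has at most $N^{1/4}$ proper 3-colourings. Build $G$ as follows.

- For each group, take a clique on $8g$ vertices. It has one vertex for each proper colouring of the group, and its other vertices are dummies.
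- Join two colourings of different groups if together they make an edge of $H$ monochromatic.
- Add a vertex $z$ adjacent to exactly the dummies.

An independent set of size $g+1$ must contain $z$ and one non-dummy vertex from each clique. Hence $\alpha(G)\ge g+1$ if and only if $H$ is 3-colourable.

The graph $G$ has $n=8g^2+1$ vertices. There are at most $2N^{3/2}\le8g^2$ edges between different cliques, and at most $8g^2$ edges at $z$. So its average degree satisfies $d=\Theta(g)$ and $d+1\le8g+4$, which gives
$$\frac n{d+1}\ge g-\frac12.$$

If $n/(d+1)>g$, then $H$ is 3-colourable by Turán's theorem. Otherwise $H$ is 3-colourable exactly when $\alpha(G)\ge n/(d+1)+1$. Since $d\log d=\Theta(N)$, a $2^{o(d\log d)}n^{O(1)}$-time algorithm for this question would contradict ETH.

For the clique problem, take $r=g-1$. Then $n+2|E(G)|=n(d+1)\le n^2/r$. By convexity, $G$ has no more edges than the complement of the $r$-partite Turán graph. So $\overline G$ has at least $t_r(n)$ edges, and it contains $K_{r+2}$ exactly when $H$ is 3-colourable. Here $\xi=\Theta(g)$, so $\xi\log\xi=\Theta(N)$, and the lower bound follows in the same way.

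Finally, a compression to $O(d)$ or $O(\xi)$ vertices, followed by exhaustive search, would decide 3-colourability in time $2^{O(N/\log N)}$. ∎

## References

- [AK] N. Alon, N. Kahale. Approximating the independence number via the ϑ-function. *Math. Programming* 80 (1998).
- [AKS] P. Austrin, S. Khot, M. Safra. Inapproximability of vertex cover and independent set in bounded degree graphs. *Theory of Computing* 7 (2011).
- [B] N. Bansal. Approximating independent sets in sparse graphs. SODA 2015.
- [BE] R. Bar-Yehuda, S. Even. A local-ratio theorem for approximating the weighted vertex cover problem. *Ann. Discrete Math.* 25 (1985).
- [BGG] N. Bansal, A. Gupta, G. Guruganesh. On the Lovász theta function for independent sets in sparse graphs. STOC 2015; arXiv:1504.04767.
- [BH] R. Boppana, M. M. Halldórsson. Approximating maximum independent sets by excluding subgraphs. *BIT* 32 (1992).
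- [BK] A. Bhangale, S. Khot. UG-hardness to NP-hardness by losing half. *Theory of Computing* 18(5) (2022).
- [CFG+] M. Cygan, F. V. Fomin, A. Golovnev, A. S. Kulikov, I. Mihajlin, J. Pachocki, A. Socała. Tight lower bounds on graph embedding problems. *J. ACM* 64 (2017).
- [D] E. Davies. Random independent sets and local sparsity. arXiv:2609.04654.
- [F] U. Feige. Approximating maximum clique by removing subgraphs. *SIAM J. Discrete Math.* 18 (2004).
- [FGSS] F. V. Fomin, P. A. Golovach, D. Sagunov, K. Simonov. Turán's theorem through algorithmic lens. arXiv:2307.07456.
- [Fü] Z. Füredi. A proof of the stability of extremal graphs, Simonovits' stability from Szemerédi's regularity. *J. Combin. Theory Ser. B* 115 (2015).
- [GLS] M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization.* Springer, 1988.
- [Hd] M. M. Halldórsson. Approximations of weighted independent set and hereditary subset problems. *J. Graph Algorithms Appl.* 4 (2000).
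- [Hp] E. Halperin. Improved approximation algorithms for the vertex cover problem in graphs and hypergraphs. *SIAM J. Comput.* 31 (2002).
- [HR] M. M. Halldórsson, J. Radhakrishnan. Improved approximations of independent sets in bounded-degree graphs via subgraph removal. *Nordic J. Comput.* 1 (1994).
- [KMS] D. Karger, R. Motwani, M. Sudan. Approximate graph coloring by semidefinite programming. *J. ACM* 45 (1998).
- [KW] D. Kleitman, K. Winston. On the number of graphs without 4-cycles. *Discrete Math.* 41 (1982).
- [L] S. Lovett. Approximating independent sets using additive combinatorics. arXiv:2610.25047.
- [O] OpenAI. A logarithmic independence bound for clique-free graphs. Preprint, September 2026, github.com/openai/math.
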